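\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\newcommand{\M}{\mathfrak M}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}

\title[Hejhal's Law for Two Thirds of the Zeros]
{Hejhal's Law and Uniform Distribution Modulo One, Unconditionally,
for Two Thirds of the Zeros of the Zeta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gaussian law for $\log|\zeta'(\rho)|$, and its independence from the ordinate $\g$ modulo one, are known on the Riemann hypothesis together with a spacing hypothesis for the zeros. Assuming neither, we show that the number of simple zeros on the critical line with $\log|\zeta'(\rho)|$ in a given interval and $\g$ in a given arc modulo one is at least $67.25\%$ of the predicted number. The arc may be as short as a large multiple of the mean gap between zeros, and the interval may be short and lie far out in the tails. It follows that both laws hold exactly along a sequence containing more than two thirds of all the zeros.
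\end{abstract}

\maketitle

\section{Introduction}

The positive ordinates of the nontrivial zeros $\rho=\beta+i\g$ of the Riemann zeta function are uniformly distributed modulo one. Rademacher~\cite{Rad} showed this on the Riemann hypothesis, and Elliott~\cite{Ell} and Hlawka~\cite{Hla} removed that assumption. Much less is known unconditionally about the distribution of $\zeta'(\rho)$, and about its relation to $\g$ modulo one. These are the subjects of this paper.

Counted with multiplicity, the number of zeros with $0<\g\le T$ is
\be\label{count}
N(T)=\frac{T}{2\pi}\log\frac{T}{2\pi}-\frac{T}{2\pi}+O(\log T).
\ee
If $\g>0$ and $\rho$ has multiplicity $m_\rho$, put
\[
\cV(\rho)=\frac{\log\big(|\zeta^{(m_\rho)}(\rho)|/(\log\g)^{m_\rho}\big)}{\sqrt{\frac12\log\log\g}}.
\]
Let $\G_{[a,b]}$ be the sequence, in increasing order, of the ordinates of the zeros with $\cV(\rho)\in[a,b]$. Let $\G^*_{[a,b]}$ be the subsequence coming from zeros that are \emph{simple and on the critical line}. Write
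\[
\Phi(a,b)=\frac1{\sqrt{2\pi}}\int_a^b e^{-x^2/2}\,dx .
\]

Hejhal~\cite{Hej} proved that $\cV(\rho)$ is asymptotically standard normal, assuming the Riemann hypothesis and a spacing hypothesis, and \c{C}i\c{c}ek~\cite{Cic} obtained a rate of convergence. In the form used in \cite{Cic}, the spacing hypothesis asks that for some $\delta>0$ the upper proportion of gaps between consecutive ordinates not exceeding $\lambda/\log T$ be $O(\lambda^\delta)$. On the same two hypotheses, \c{C}i\c{c}ek and Gonek~\cite{CG} showed that $\G_{[a,b]}$ and $\G^*_{[a,b]}$ are uniformly distributed modulo one. Thus, conditionally,
\be\label{conditional}
\#\big\{\g\in\G^*_{[a,b]}:\g\le T,\ \{\g\}\in I\big\}=\big(|I|\,\Phi(a,b)+o(1)\big)N(T)
\ee
for every arc $I$ of $\mathbb R/\mathbb Z$. Our main theorem gives the lower bound in \eqref{conditional} with no hypothesis, at the cost of the factor
\[
C_0=\frac32-\frac1{\sqrt2}\cot\frac1{\sqrt2}=0.6725007\ldots.
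\]

\begin{theorem}\label{thm1}
Fix $0\le\kappa<1$ and $\e>0$. There is a constant $B$ such that the following holds for all large $T$. If $I$ is an arc with $|I|\ge B/\log T$, and
\[
\max(|a|,|b|)\le\frac{\sqrt{\log\log T}}{(\log\log\log T)^3},\qquad
b-a\ge\frac{(\log\log\log T)^3}{\sqrt{\log\log T}},
\]
then
\[
\#\big\{\g\in\G^*_{[a,b]}:\kappa T<\g\le T,\ \{\g\}\in I\big\}
\ge(C_0-\e)\,|I|\,\Phi(a,b)\,\big(N(T)-N(\kappa T)\big).
\]
\end{theorem}

The arc may have the order of the mean gap between zeros. The range of $a$ and $b$ is also much wider than in the conditional theorem of \cite{CG}, which requires $\Phi(a,b)\gg1$ and $\max(|a|,|b|)\ll(\log\log\log T)^{1/2-\e}$.

By discarding surplus zeros we can turn the inequality into an asymptotic formula.

\begin{theorem}\label{thm2}
There is a set $\mathcal S$ of simple zeros on the critical line such that, for every fixed arc $I$ and fixed $-\infty\le a<b\le\infty$,
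\[
\#\big\{\rho\in\mathcal S:0<\g\le T,\ \{\g\}\in I,\ \cV(\rho)\in[a,b]\big\}
=\big(C_0|I|\,\Phi(a,b)+o(1)\big)N(T).
\]
\end{theorem}

So the conclusions of Hejhal and of \c{C}i\c{c}ek and Gonek hold unconditionally on a set of zeros of density $C_0$. For upper tails we also obtain the predicted upper bound, with all zeros counted.

\begin{theorem}\label{thm3}
For every fixed arc $I$ of positive length and every fixed real $a$,
\[
C_0+o(1)\le
\frac{\#\big\{\g\in\G_{[a,\infty)}:\g\le T,\ \{\g\}\in I\big\}}{|I|\,\Phi(a,\infty)\,N(T)}
\le1+o(1).
\]
\end{theorem}

\c{C}i\c{c}ek and Gonek also proved the equidistribution of the scaled numbers $\g(\log T)/2\pi$, using a further conjecture of Gonek~\cite{Gon} on the sums $\sum x^{i\g}$. Theorem~\ref{thm1} shows that their sequences have positive lower density among the zeros. A simple metric argument, of the kind used by Erd\H{o}s and Taylor~\cite{ET}, then gives the following.

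\begin{theorem}\label{thm4}
Fix $a<b$, and let $\G$ be $\G_{[a,b]}$, $\G^*_{[a,b]}$, or the sequence of all positive ordinates.
\begin{enumerate}
\item[(i)] The sequence $(\alpha\g)_{\g\in\G}$ is uniformly distributed modulo one for all real $\alpha$ outside a set of Hausdorff dimension zero.
\item[(ii)] Let $\e>0$. The $T\in[Y,2Y]$ for which the numbers $\g(\log T)/2\pi$, with $\g\in\G$ and $\g\le T$, have discrepancy greater than $\e$ modulo one lie in $O_{\e,\G}(1)$ intervals of length one.
\end{enumerate}
\end{theorem}

We do not prove \eqref{conditional} itself, which would imply that almost all zeros are simple and on the critical line. Nor can we rule out that $\alpha=1$, or some large $T$, is exceptional for $\G_{[a,b]}$ in Theorem~\ref{thm4}.

The constant $C_0$ is that of Montgomery and Taylor~\cite{Mon}. The theorem that a proportion $C_0$ of the zeros are simple and on the critical line was found by the AI model Claude and verified by Alp\"oge and Furman~\cite{AF}; see \cite{Kna} for a slightly larger constant. Lamzouri~\cite{La1} gave another proof by means of a Hilbert space inequality, which we use. In \cite{La2} he showed that over $65\%$ of the zeros are isolated from their neighbours, and combined this with the method of Bombieri and Hejhal~\cite{BH} to study linear combinations of two $L$-functions. These results give no lower bound in a set of heights of density less than $0.32$. The sets in Theorem~\ref{thm1} may have density smaller than $1/\log T$.

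We therefore apply the Hilbert space inequality separately in windows holding a bounded number of zeros. The windows are placed along an arithmetic progression, with a weight that prescribes the value of a short sum over primes. We show that this weight disturbs neither the pair correlation of the zeros nor their closeness to the critical line. Weighting a statistic of zeros by a prime sum is an idea of Radziwi{\l}{\l} and Soundararajan~\cite{RS}, who obtained conditional Gaussian lower bounds for central values in this way; see also \cite{FGM}. Mollified moments on progressions were studied by Li and Radziwi{\l}{\l}~\cite{LR}. The use of Baker's theorem for $e^{2\pi}$ follows \cite{CG}.

We write $e(x)=e^{2\pi ix}$, $\widehat f(v)=\int f(x)e(-vx)\,dx$, and
\[
L=\log T,\qquad \Psi=\log\log T .
\]
The letters $c$ and $C$ stand for positive constants, not always the same ones.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

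Fix a smooth function $U$ with compact support in $(\kappa,1)$, with $0\le U\le1$ and $\widehat U(0)>0$. For a real number $u$ define the mean
\[
\M F=\frac1{T\widehat U(0)}\sum_{t\in\mathbb Z+u}U(t/T)F(t).
\]
Let $V$ be real with $|V|\le\Psi/(\log\Psi)^3$, and set
\[
X=\exp(L/\Psi^7),\qquad P(t)=\Re\sum_{p\le X}p^{-1/2-it},\qquad
W(t)=W_V(t)=e^{-(P(t)-V)^2/2}.
\]
The formula $\bE F=\M(WF)/\M W$ defines the expectation for a probability measure $\bP$ on a finite set of points $t\asymp T$. All estimates below are uniform in $u$ and $V$.

Given $R\ge2$, the \emph{window at $t$} is the interval $[t,t+2\pi R/L)$. Among the zeros with ordinate in this window, let $n_1(t)$ be the number that are simple, lie on the critical line, and satisfy
\[
\big|\log(|\zeta'(\rho)|/L)-V\big|\le(\log\Psi)^2 .
\]
Let $n_2(t)$ be the number of zeros with ordinate in the window, counted with multiplicity, that satisfy
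\[
\log\big(|\zeta^{(m_\rho)}(\rho)|/L^{m_\rho}\big)\le V+(\log\Psi)^2 .
\]
Everything rests on the following lemma, which is proved in Section~\ref{sec3}.

\begin{lem}\label{main}
We have
\be\label{mass}
\frac{\M W}{\sqrt{2\pi}}=(1+o(1))\frac{e^{-V^2/\Psi}}{\sqrt{\pi\Psi}}.
\ee
Moreover, for each $\e>0$ there is an $R$ such that, for all large $T$,
\[
\bE\,n_1\ge(C_0-\e)R\qquad\text{and}\qquad \bE\,n_2\ge(1-\e)R .
\]
\end{lem}

To deduce Theorem~\ref{thm1}, put
\[
J=\big[a\sqrt{\Psi/2}+2(\log\Psi)^2,\ b\sqrt{\Psi/2}-2(\log\Psi)^2\big].
\]
In our range of $V$, the function $e^{-V^2/\Psi}$ changes by a bounded factor over an interval of length $(\log\Psi)^3$. Also $|J|\gg(\log\Psi)^3$. Hence
\be\label{Jmass}
\int_J\frac{e^{-V^2/\Psi}}{\sqrt{\pi\Psi}}\,dV=(1+o(1))\Phi(a,b).
\ee
For $\g\asymp T$ we have $\log\g=L+O(1)$ and, by \eqref{count}, $m_\rho\ll L$. Therefore
\be\label{normalise}
\sqrt{\Psi/2}\;\cV(\rho)=\big(1+O(1/L)\big)\Big(\log\big(|\zeta^{(m_\rho)}(\rho)|/L^{m_\rho}\big)+O(1)\Big).
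\ee
Let $n(t)$ be the number of elements of $\G^*_{[a,b]}$ in the window at $t$. By \eqref{normalise}, $n(t)\ge n_1(t)$ whenever $V\in J$. Since $\int_JW_V(t)\,dV\le\sqrt{2\pi}$, Lemma~\ref{main} and \eqref{Jmass} give
\[
\M n\ge\int_J\frac{\M(W_Vn)}{\sqrt{2\pi}}\,dV
\ge\int_J\frac{\M W_V}{\sqrt{2\pi}}\,\bE\,n_1\,dV
\ge(C_0-\e+o(1))\,R\,\Phi(a,b).
\]
The windows that occur here are disjoint and lie in $(\kappa T,T]$. So each arc $[u,u+2\pi R/L)$ contains the fractional parts of at least
\[
(C_0-\e+o(1))\,R\,\Phi(a,b)\,T\widehat U(0)
\]
elements of $\G^*_{[a,b]}\cap(\kappa T,T]$. If $B$ is large enough, $I$ contains at least $(1-\e)|I|L/(2\pi R)$ disjoint arcs of this kind. We choose $U$ with $\widehat U(0)\ge(1-\e)(1-\kappa)$. Since $N(T)-N(\kappa T)\sim(1-\kappa)TL/2\pi$ and $\e$ is arbitrary, Theorem~\ref{thm1} follows.

\section{Proof of Lemma \ref{main}}\label{sec3}

We first compare $\bE$ with a random model. We then show that, with high probability, $\zeta'(\rho)$ has the expected size at each isolated zero in the window. Finally we count the isolated zeros.

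\subsection*{Mean values}
For a positive rational $r=m/n$ in lowest terms, let $H(r)=mn$. Let $Z_p$, for $p$ prime, be independent random variables uniformly distributed on the unit circle, and write $\E$ for their expectation. If $F(t)=\sum_rc_rr^{-it}$ is a finite sum, let $F^*$ be the random variable obtained by replacing each $p^{-it}$ by $Z_p$. Thus $\E F^*=c_1$.

\begin{lem}\label{meanvalue}
Fix $0<\theta<1$ and put $\e_0=(1-\theta)/10$. Suppose that $c_r=0$ for $H(r)>T^{2\theta}$, and that $|c_r|\le B_0H(r)^{-1/2+\e_0}$ for all $r$. Then
\[
\M F=\E F^*+O\big(B_0e^{-cL/\Psi}\big).
\]
\end{lem}

\begin{proof}
By Poisson summation, $\M1=1+O(T^{-10})$, and $\M(r^{-it})\ll T^{-10}$ unless
\be\label{near}
|\log r-2\pi\ell|\le T^{-1+\e_0}
\ee
for some integer $\ell\ll L$. It remains to bound the sum of $|c_r|$ over the $r\neq1$ satisfying \eqref{near}.

For $r\ne1$, any integer $\ell$, and $H=\max(H(r),16)$, we have
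\[
|\log r-2\pi\ell|\ge\exp(-C\log H\log\log H).
\]
This is elementary if $\ell=0$ or $|\ell|>\log H$. Otherwise it is Baker's theorem \cite[Theorem~1]{Bak} for the form $\log r+2i\ell\log(-1)$, which is nonzero because $e^{2\pi\ell}$ is transcendental. So \eqref{near} forces $H(r)\ge H_0=e^{cL/\Psi}$.

Suppose that distinct fractions $m/n$ and $m'/n'$ satisfy \eqref{near} with the same $\ell$, and that $mn$ and $m'n'$ lie in $[Q,2Q)$. Then $mn'$ and $m'n$ are distinct integers with ratio $1+o(1)$ and product less than $4Q^2$. The logarithms of the two fractions therefore differ by $\gg1/Q$. Hence there are $\ll1+QT^{-1+\e_0}$ such fractions. Summing over $\ell$ and dyadic $Q$, we obtain the bound
\[
\ll B_0L\big(H_0^{-1/2+\e_0}+T^{\theta-1+3\e_0}\big),
\]
which suffices.
\end{proof}

Call $D$ \emph{admissible} if, for a fixed $\theta<1$,
\[
D(t)=\sum_{n\le T^\theta}\frac{a_nn^{-it}+b_nn^{it}}{\sqrt n},\qquad |a_n|+|b_n|\ll L^Cd(n).
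\]
Every translate $D(t+\tau)$, with $\tau$ real, is then admissible as well.

\begin{lem}\label{transfer}
Let $G(x)$ be $e^{-x^2/2}$ or $e^{-x^2/4}$, and let $D$ be admissible. Then
\be\label{tr}
\M\big(G(P-V)|D|^2\big)=\E\big(G(P^*-V)|D^*|^2\big)+O(L^{-10})
\ee
and
\be\label{llt}
\E\,G(P^*-V)=(1+o(1))\,\widehat G(0)\,\frac{e^{-V^2/\Psi}}{\sqrt{\pi\Psi}} .
\ee
\end{lem}

\begin{proof}
The coefficients of $|D|^2$ are supported on $H(r)\le T^{2\theta}$, and by the divisor bound they are $\ll_\e L^CH(r)^{-1/2+\e}$. Also $\E|D^*|^4\ll L^C$. Multiplication by $P$ increases the bound for the coefficients, and the bound for $H(r)$, by a factor of at most $X$. Let $K=2\lfloor\Psi^4\rfloor$, so that $X^K\le e^{2L/\Psi^3}$. Lemma~\ref{meanvalue}, with $(1+\theta)/2$ in place of $\theta$, gives
\be\label{moments}
\M(P^k|D|^2)=\E\big((P^*)^k|D^*|^2\big)+O(e^{-cL/\Psi})\qquad(0\le k\le K).
\ee

Write $G(x)=\int e^{i\omega x}\,d\mu(\omega)$, where $\mu$ is a Gaussian probability measure of variance at most $1$. The range $|\omega|>\Psi$ contributes $\ll L^Ce^{-\Psi^2/2}$ to each side of \eqref{tr}. For $|\omega|\le\Psi$ we replace $e^{i\omega P}$ by the first $K$ terms of its Taylor series, with an error of at most $(\Psi P)^K/K!$, and do the same for $P^*$. The Taylor terms are covered by \eqref{moments}. Since $\E(P^*)^{2K}\le(CK\Psi)^K$, \eqref{moments} and the Cauchy--Schwarz inequality show that the errors contribute
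\[
\ll L^C\big(C\Psi^{3/2}K^{-1/2}\big)^K+e^{-cL/\Psi}\ll L^{-10}.
\]
This proves \eqref{tr}.

For \eqref{llt}, put $\varsigma^2=\frac12\sum_{p\le X}p^{-1}=\frac12\Psi+O(\log\Psi)$ and $k=V/\varsigma^2=o(1)$. Expanding the cumulant generating function of each $\Re Z_p/\sqrt p$, we find that $\log\E e^{kP^*}=\frac12\varsigma^2k^2+O(k^4)$. Let $\E_k$ be the expectation for the measure with density proportional to $e^{kP^*}$. Under it the variables $\Re Z_p/\sqrt p$ remain independent, and their sum has mean $V+O(|k|^3)$ and variance $\varsigma^2+O(k^2)$. As $\sum p^{-3/2}$ converges, the Berry--Esseen theorem applies with error $O(\varsigma^{-3})$. The function $G(x)e^{-kx}$ has total variation $O(1)$, so
\[
\E\,G(P^*-V)=e^{-kV}\,\E e^{kP^*}\cdot\E_k\big(G(P^*-V)e^{-k(P^*-V)}\big)
=(1+o(1))\frac{\widehat G(0)}{\sqrt{2\pi}\,\varsigma}e^{-V^2/2\varsigma^2}.
\]
Since $V^2\Psi^{-2}\log\Psi=o(1)$, we may replace $\varsigma^2$ by $\Psi/2$.
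\end{proof}

Taking $D=1$ proves \eqref{mass}, and also shows that
\be\label{PnearV}
\bP\big(|P-V|>\log\Psi\big)\le e^{-(\log\Psi)^2/4}\,\frac{\M\big(e^{-(P-V)^2/4}\big)}{\M W}=o(1).
\ee
Write $W^*=e^{-(P^*-V)^2/2}$ and $\E_WF=\E(W^*F)/\E W^*$. By \eqref{llt}, $\E W^*\ge1/L$ for large $T$. So for admissible $D$,
\be\label{model}
\bE|D|^2=(1+o(1))\,\E_W|D^*|^2+O(L^{-9}).
\ee
Under $\E_W$, the $Z_p$ with $p>X$ keep their joint law and are independent of the others. Since $W^*\le1$ and $L^{1/\Psi}=e$, H\"older's inequality gives, for any random variable $F\ge0$,
\be\label{holder}
\E_WF\le e\,(\E F^\Psi)^{1/\Psi}.
\ee

Now let $a(n)\ll L^C$ be supported on prime powers $n\le T^\theta$. Then
\be\label{primes}
\bE\Big|\sum_n\frac{a(n)}{n^{1/2+it}}\Big|^2\ll
\sum_{p>X}\frac{|a(p)|^2}p+\Psi\sum_{p\le X}\frac{|a(p)|^2}p
+\Psi\sum_p\Big(\sum_{k\ge2}\frac{|a(p^k)|}{p^{k/2}}\Big)^2+L^{-9}.
\ee
Indeed, after \eqref{model} the primes $p>X$ are handled by orthogonality. For the other terms we use \eqref{holder} and the inequality $\|\sum F_p\|_q^2\ll q\sum\|F_p\|_\infty^2$, valid for $q\ge2$ and independent $F_p$ of mean zero.

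\subsection*{The zeros near $t$}
For each nontrivial zero write
\[
z_\rho=x_\rho+iy_\rho=\frac L{2\pi}\Big(\g-t-i\big(\beta-\tfrac12\big)\Big).
\]
The multiset of the $z_\rho$ is invariant under conjugation, and the window at $t$ corresponds to $0\le x_\rho<R$. Let $A$ be a large constant, and consider the following condition on $t$:
\be\label{G1}
|y_\rho|\le A+10\log(1+|x_\rho|)\qquad\text{for every }\rho .
\ee

\begin{lem}\label{density}
Uniformly for $|\tau_0|\le1$, the $\bP$-probability that $t+\tau_0$ fails to satisfy \eqref{G1} is $O(e^{-A/4})$.
\end{lem}

\begin{proof}
Choose functions $g,h:\mathbb R\to[0,1]$ of Gevrey class $2$ as follows. The function $h$ is $1$ on $(-\infty,1/20]$ and $0$ on $[1/10,\infty)$. The function $-g'$ is a probability density supported in $[0.45,0.55]$ and symmetric about $1/2$. Put
\[
M(s)=\sum_d\frac{\mu(d)}{d^s}h\Big(\frac{\log d}L\Big),\qquad
D[f](t)=M(\tfrac12+it)\sum_n\frac1{n^{1/2+it}}f\Big(\frac{\log n}L\Big).
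\]
We first show that
\be\label{mollified}
\bE\,|\zeta M(\tfrac12+it+i\tau)|^2\ll1\qquad(|\tau|\le2\sqrt T).
\ee

For $2\pi xy=t$ and $x,y\ge1$, the approximate functional equation \cite[(4.12.4)]{Tit} reads
\[
\zeta(\tfrac12+it)=\sum_{n\le x}n^{-1/2-it}+\chi(\tfrac12+it)\sum_{n\le y}n^{-1/2+it}+O(x^{-1/2}+y^{-1/2}),
\]
with $|\chi(\frac12+it)|=1$. Take $x=T^v$ and integrate against $-g'(v)$. For $t\asymp T$ we have $b_t:=1-\log(t/2\pi)/L\ll1/L$ and $M(\frac12+it)\ll T^{1/20}$. We obtain
\begin{align*}
|\zeta M(\tfrac12+it)|&\le|D[g](t)|+|D[g(\cdot+b_t)](t)|+O(1)\\
&\le2|D[g](t)|+\int_{-1/10}^{1/10}|D[g'(\cdot+b)](t)|\,db+O(1).
\end{align*}
Let $f$ be $g$ or one of the functions $g'(\cdot+b)$, and let $D(t)=D[f](t+\tau)$. This is admissible with $\theta=3/4$. By \eqref{model} it is enough to show that $\E_W|D^*|^2\ll1$.

We use the Fourier treatment of smooth sieve weights, as in \cite[Appendix D]{GT}. After multiplying $f$ and $h$ by a Gevrey cutoff equal to $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$, we have $\widehat f(\omega),\widehat h(\omega)\ll e^{-c\sqrt{|\omega|}}$. Put $\mathcal F(s)=\prod_{p\le T}(1-Z_pp^{-s})^{-1}$. Then
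\[
D^*=\iint\widehat f(\omega)\widehat h(\omega')\frac{\mathcal F(s_\omega)}{\mathcal F(s_{\omega'})}\,d\omega\,d\omega',
\qquad s_\omega=\tfrac12+i\tau-\frac{2\pi i\omega}L .
\]
Let $\Omega=2+|\omega|+|\omega'|$. We have $|\mathcal F(s_\omega)/\mathcal F(s_{\omega'})|^2=\exp(\sum_{p\le T}F_p)$, where $F_p$ depends only on $Z_p$, has mean zero, and satisfies
\[
F_p\ll p^{-1/2}\min\big(1,\Omega(\log p)/L\big).
\]
Thus $\sum_{p\le T}\|F_p\|_\infty^2\ll\log\Omega$ and $\sum_{p\le X}\|F_p\|_\infty^2\ll\Omega^2\Psi^{-14}$. Hoeffding's lemma gives $\E e^{qF_p}\le\exp(q^2\|F_p\|_\infty^2/2)$ for all real $q$.

If $\Omega\le\Psi^6$, we use \eqref{holder} for the product over $p\le X$ and independence for the rest. This gives
\[
\E_W|\mathcal F(s_\omega)/\mathcal F(s_{\omega'})|^2\ll\exp(C\Omega^2\Psi^{-13})\,\Omega^C\ll\Omega^C.
\]
If $\Omega>\Psi^6$, we use $\E_WF\le L\,\E F$ and get the bound $L\Omega^C\le\exp(\Omega^{1/6})\Omega^C$. Minkowski's inequality now yields $\E_W|D^*|^2\ll1$, and \eqref{mollified} is proved.

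Next let $f_t(s)=\zeta M(s+it)-1$. Its Dirichlet coefficients vanish for $n\le T^{1/20}$ and are bounded by $d(n)$, so $f_t(s)\ll LT^{-1/20}$ when $\Re s=2$. Suppose that $\frac12\le\Re s_0\le2$ and $|\Im s_0|\le\sqrt T$. The function
\[
\big|e^{(s-s_0)^2}T^{(s-1/2)/40}\big|^2\,\bE|f_t(s)|^2
\]
is subharmonic on the rectangle $\frac12\le\Re s\le2$, $|\Im(s-s_0)|\le L$. It is bounded on the vertical sides by what we have shown, and it is $\ll T^Ce^{-L^2}$ on the horizontal sides. Hence
\be\label{decay}
\bE|f_t(s_0)|^2\ll T^{-(\Re s_0-1/2)/20}.
\ee

Take $s_0=\frac12+i\tau_0+2\pi(k+ij)/L$ with integers $2\le k\le L/10$ and $|j|\le T^{1/4}$. Suppose that $\zeta$ has a zero within $2\pi/L$ of $s_0+it$. Then $|f_t|=1$ at a point within $2\pi/L$ of $s_0$, and so the mean of $|f_t|^2$ over the disc $|s-s_0|\le4\pi/L$ is at least $1/4$. By \eqref{decay}, this has probability $\ll e^{-\pi k/10}\le e^{-k/4}$.

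If $t+\tau_0$ fails \eqref{G1}, then by symmetry it fails for a zero with $\beta>\frac12$. Since $|y_\rho|\le L/4\pi$, this zero has $|x_\rho|\le T^{1/100}$. So the event above occurs for a pair $(j,k)$ with $k\ge A+10\log(1+|j|)-O(1)$. The total probability is $\ll e^{-A/4}\sum_j(1+|j|)^{-5/2}$.
\end{proof}

We now recall two unconditional estimates of Selberg \cite[\S4]{Sel}. Let $Y=T^{1/400}$ and $t\asymp T$, and put
\[
\sigma_t=\tfrac12+2\max_\rho\big(\beta-\tfrac12,\ 2/\log Y\big),
\]
where $\rho$ runs over the zeros with $|t-\g|\le Y^{3|\beta-1/2|}/\log Y$; if there are none, the maximum is $2/\log Y$. Selberg's weights satisfy $0\le\Lambda_Y(n)\le\Lambda(n)$, agree with $\Lambda(n)$ for $n\le Y$, and vanish for $n\ge Y^3$. Set
\[
\Theta(t)=\sup_{1/2\le\sigma\le2}\Big|\sum_n\frac{\Lambda_Y(n)}{n^{\sigma+it}}\Big| .
\]
Then
\be\label{S1}
\sum_\rho\frac{\sigma_t-\frac12}{|\sigma_t+it-\rho|^2}\ll\Theta(t)+L
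\ee
and, for $\sigma\ge\sigma_t$,
\be\label{S2}
\frac{\zeta'}\zeta(\sigma+it)=-\sum_n\frac{\Lambda_Y(n)}{n^{\sigma+it}}+O\big(Y^{1/4-\sigma/2}(\Theta(t)+L)\big).
\ee

We bound $\Theta$ by the value of the sum at $\sigma=2$ plus the integral of the modulus of its derivative. Then \eqref{primes} gives, uniformly in real $\tau_0$,
\[
\bE\,\Theta(t+\tau_0)\ll\int_0^{3/2}\Big(\min(L,v^{-1})^2+\sqrt\Psi\min(\log X,v^{-1})^2\Big)dv\ll L .
\]
Let $\cG$ be the set of $t$ such that both $t$ and $t+2\pi R/L$ satisfy \eqref{G1} and $\Theta\le AL$. By Lemma~\ref{density} and Markov's inequality, for large $T$,
\be\label{PG}
\bP(\cG)\ge1-C/A ,
\ee
where $C$ is independent of $A$ and $R$.

Let $t\in\cG$. The zeros in the definition of $\sigma_t$ have $|x_\rho|\ll\exp(6\pi|y_\rho|/400)$. For these, \eqref{G1} gives $|y_\rho|\le A+O(1)+\frac12|y_\rho|$. Hence $1/L\ll\sigma_t-\frac12\ll A/L$. By \eqref{G1} again, $|\sigma_t+it-\rho|\ll_A(1+|x_\rho|)/L$ for every zero. The same is true with $t+2\pi R/L$ in place of $t$, so \eqref{S1} gives
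\be\label{local}
\sum_\rho\Big(\frac1{1+x_\rho^2}+\frac1{1+(x_\rho-R)^2}\Big)\ll_A1,
\ee
uniformly in $R$.

Call an element of a multiset of complex numbers \emph{$\delta$-isolated} if it is real, simple, and at distance at least $\delta$ from all the other elements.

\begin{lem}\label{values}
Fix $A$, $R$ and $\delta>0$. For all $t\in\cG$ outside a set of probability $o(1)$, every zero in the window at $t$ is counted by $n_2(t)$. If in addition $z_\rho$ is $\delta$-isolated among all the $z_{\rho'}$, then $\rho$ is counted by $n_1(t)$.
\end{lem}

\begin{proof}
Here constants may depend on $A$, $R$ and $\delta$. Put $s_1=\frac12+C_1A/L+it$, where $C_1$ is a large absolute constant. For $t\in\cG$ we have $\Re s_1\ge\sigma_t$. Also $|s_1-\rho|\gg(1+|x_\rho|)/L$ for all $\rho$; this is clear if $|x_\rho|\ge1$, and follows from \eqref{G1} otherwise. By \eqref{local} and \eqref{S2},
\be\label{at s1}
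\sum_\rho|s_1-\rho|^{-2}\ll L^2\qquad\text{and}\qquad\frac{\zeta'}\zeta(s_1)\ll L .
\ee

The zeros in the window lie in a disc $|s-s_1|\le B_1/L$ with $B_1\ll1$. Hadamard's product for Riemann's $\xi$-function gives
\[
\frac{\xi(s)}{\xi(s_1)}=\exp\Big((s-s_1)\frac{\xi'}\xi(s_1)\Big)
\prod_\rho\Big(1-\frac{s-s_1}{\rho-s_1}\Big)\exp\Big(\frac{s-s_1}{\rho-s_1}\Big).
\]
The logarithmic derivative of $\xi/\zeta$ is $O(L)$ near $s_1$. It follows from \eqref{at s1} that, for $|s-s_1|\le2B_1/L$,
\[
|\zeta(s)|\asymp|\zeta(s_1)|\prod_{|\rho-s_1|\le4B_1/L}L|s-\rho| ,
\]
and that this product has $O(1)$ factors. By Cauchy's estimate, $\zeta^{(m_\rho)}(\rho)\ll L^{m_\rho}|\zeta(s_1)|$ for every zero in the window. If $z_\rho$ is $\delta$-isolated, then letting $s\to\rho$ gives $|\zeta'(\rho)|\asymp L|\zeta(s_1)|$.

It remains to compare $\log|\zeta(s_1)|$ with $V$. Integrating \eqref{S2}, we have on $\cG$
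\[
\log|\zeta(s_1)|-P(t)=\Re\Big(\sum_{n\ge2}\frac{\Lambda_Y(n)}{n^{s_1}\log n}-\sum_{p\le X}\frac1{p^{1/2+it}}\Big)+O(1).
\]
The terms $n=p^k$ with $k\ge2$ and $p\le\Psi$ contribute $O(\log\Psi)$. By \eqref{primes}, the rest of the expression in parentheses has mean square
\[
\ll\sum_{X<p\le T}\frac1p+\Psi\sum_{p\le X}\frac{\log^2p}{pL^2}+\Psi\sum_{p>\Psi}\frac1{p^2}+1\ll\log\Psi .
\]
With \eqref{PnearV}, this shows that $\log|\zeta(s_1)|=V+O(\log\Psi)$ on $\cG$, outside a set of probability $o(1)$. The lemma follows.
\end{proof}

\subsection*{Counting isolated zeros}
Let $\eta$ be smooth, real and even, with compact support in $(-\frac12,\frac12)$ and $\int\eta^2=1$. Put $\psi=\eta^2*\eta^2$. Then $0\le\psi\le\psi(0)$, $\int\psi=1$, and $\psi$ is supported in $[-\lambda,\lambda]$ for some $\lambda<1$. Set
\[
C(\eta)=\psi(0)+\int|v|\psi(v)\,dv .
\]
The infimum of $C(\eta)$ is $2-C_0$, by the calculation of Montgomery and Taylor \cite{Mon}; see also \cite[\S3]{La1}.

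For a finite multiset $\cZ$ that is invariant under conjugation, let
\[
Q(\cZ)=\sum_{z,z'\in\cZ}\widehat\psi(z-z')=\int\psi(v)\Big|\sum_{z\in\cZ}e(vz)\Big|^2dv .
\]
Lamzouri's inequality \cite[Proposition 2.1]{La1} states that $\cZ$ has at least $2|\cZ|-Q(\cZ)$ simple real elements. For multisets of bounded size, compactness lets us replace ``simple'' by ``isolated''.

\begin{lem}\label{robust}
For each $B_2$ there is a $\delta>0$ with the following property. Every conjugation invariant multiset $\cZ$ of at most $B_2$ points in the disc $|z|\le B_2$ has at least $2|\cZ|-Q(\cZ)-1$ elements that are $\delta$-isolated.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\cZ_j$ for $\delta=1/j$. Along a subsequence they have the same size and converge to a conjugation invariant multiset $\cZ$, and $Q(\cZ_j)\to Q(\cZ)$. A small fixed disc about a simple real element of $\cZ$ contains exactly one element of $\cZ_j$ when $j$ is large. That element is real, by invariance, and it is $(1/j)$-isolated for large $j$. Lamzouri's inequality for $\cZ$ now gives a contradiction.
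\end{proof}

Let $\cZ_t$ be the multiset of the $z_\rho$ with $0\le x_\rho<R$.

\begin{lem}\label{pair}
Fix $\eta$, $A$ and $R$. For large $T$,
\[
\bE\big(1_{\cG}|\cZ_t|\big)\ge(1-C/A)R-O(\sqrt R)
\qquad\text{and}\qquad
\bE\big(1_{\cG}\,Q(\cZ_t)\big)\le C(\eta)R+O(\sqrt R).
\]
The implied constants may depend on $\eta$ and $A$, but not on $R$.
\end{lem}

\begin{proof}
Fix $\theta\in(\lambda,1)$. Choose $\phi$ so that $\widehat\phi$ is smooth, real and even, is supported in $|v|\le\theta-\lambda$, and satisfies $|\widehat\phi|\le\widehat\phi(0)=1$. Define
\[
w(z)=\int_0^R\phi(z-x')\,dx',\qquad S(v)=\sum_\rho w(z_\rho)e(vz_\rho)\qquad(|v|\le\lambda).
\]
The function $\phi$ is entire, its integral over any horizontal line is $1$, and
\[
\phi(x+iy)\ll e^{2\pi(\theta-\lambda)|y|}(1+|x|)^{-66}.
\]
Hence, for $z=x+iy$ and uniformly in $R$,
\[
\big(w(z)-1_{[0,R)}(x)\big)e(vz)\ll e^{2\pi|y|}\big((1+|x|)^{-65}+(1+|x-R|)^{-65}\big).
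\]
Since $20\pi<63$, condition \eqref{G1} at the two ends of the window and \eqref{local} give
\be\label{sharp}
\sum_{z\in\cZ_t}e(vz)=S(v)+O_A(1)\qquad(t\in\cG,\ |v|\le\lambda).
\ee

Apply the explicit formula \cite[Theorem 5.12]{IK} to the function $w(z)e(vz)$ of $r$, where $z=L(r-t)/2\pi$. The contribution of the pole is negligible. The gamma factor contributes
\[
\frac1L\int w(x)e(vx)\Big(\Re\frac{\G'}{\G}\Big(\frac14+\frac i2\Big(t+\frac{2\pi x}L\Big)\Big)-\log\pi\Big)dx
=\widehat w(-v)+O_R(1/L).
\]
Therefore
\[
S(v)=\widehat w(-v)-\frac1L\sum_{n\le T^\theta}\frac{\Lambda(n)}{\sqrt n}
\Big(\widehat w\Big(\frac{\log n}L-v\Big)n^{-it}+\widehat w\Big(-\frac{\log n}L-v\Big)n^{it}\Big)+O_R(1/L).
\]
By \eqref{primes}, the primes $p\le X$ and the higher prime powers give a sum of mean square $o(1)$. What remains is admissible and involves only primes $p>X$, so in \eqref{model} the weight has no effect on it. Orthogonality and Mertens' theorem give, uniformly for $|v|\le\lambda$,
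\begin{align*}
\bE|S(v)|^2&=|\widehat w(v)|^2+\int|v'|\,|\widehat w(v'-v)|^2\,dv'+o(1),\\
\bE|S(0)-R|^2&=\int|v'|\,|\widehat w(v')|^2\,dv'+o(1).
\end{align*}

Now $\widehat w$ is supported in $[-1,1]$ and $|\widehat w(v)|\le|\sin(\pi Rv)/\pi v|$. So $\int|\widehat w|^2\le R$ and $\int|v||\widehat w(v)|^2dv\ll\log R$. Using $|v'|\le|v|+|v'-v|$, we deduce that
\[
\int\psi(v)\,\bE|S(v)|^2\,dv\le C(\eta)R+O(\log R)
\qquad\text{and}\qquad\bE|S(0)-R|^2\ll\log R .
\]
The first of these, with \eqref{sharp} and Minkowski's inequality, gives the bound for $Q(\cZ_t)$. The second, with \eqref{sharp} at $v=0$ and \eqref{PG}, gives the bound for $|\cZ_t|$.
\end{proof}

We can now finish the proof of Lemma~\ref{main}. Choose $\eta$ with $C(\eta)\le2-C_0+\e/4$. Then choose $A$ large, and then $R$ large in terms of $A$. By \eqref{G1} and \eqref{local}, the multisets $\cZ_t$ with $t\in\cG$ satisfy the hypotheses of Lemma~\ref{robust} with some $B_2=B_2(A,R)$. Let $\delta$ be the number supplied by that lemma.

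At most two of the $\delta$-isolated elements of $\cZ_t$ are at distance less than $\delta$ from $0$ or $R$. The others are $\delta$-isolated among all the $z_\rho$. So by Lemmas \ref{values} and \ref{robust},
\[
n_1(t)\ge2|\cZ_t|-Q(\cZ_t)-3\qquad\text{and}\qquad n_2(t)=|\cZ_t|
\]
for $t\in\cG$ outside a set of probability $o(1)$. Since $|\cZ_t|\le B_2$ on $\cG$, that set costs $o(1)$ in expectation. Lemma~\ref{pair} therefore gives
\begin{align*}
\bE\,n_1&\ge\big(2-C(\eta)-2C/A\big)R-O_{\eta,A}(\sqrt R)\ge(C_0-\e)R,\\
\bE\,n_2&\ge(1-C/A)R-O_{\eta,A}(\sqrt R)\ge(1-\e)R .
\end{align*}
This proves Lemma~\ref{main}, and with it Theorem~\ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

Let $\nu$ be the product of Lebesgue measure on $[0,1)$ and the standard Gaussian measure on $\mathbb R$. For each integer $k\ge2$, divide $[0,1)\times[-k,k)$ into $2k^3$ half-open squares of side $1/k$. We apply Theorem~\ref{thm1} to slightly smaller closed squares. It gives a number $T_k$ such that, for $T\ge T_k$, each square $\mathcal B$ contains at least
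\be\label{quota}
\Big\lfloor\Big(C_0-\frac1k\Big)\,\nu(\mathcal B)\,\big(N(T+T/k)-N(T)\big)\Big\rfloor
\ee
of the points $(\{\g\},\cV(\rho))$ with $\rho$ simple, $\beta=\frac12$ and $T<\g\le T+T/k$.

Divide a half-line into consecutive blocks $(T,T+T/k]$, where $k=k(T)$ tends to infinity so slowly that $T\ge T_k$ and $k\le\log T$. From each block and each square, put exactly the number \eqref{quota} of such zeros into $\mathcal S$. In a block, the proportion of all zeros that belong to $\mathcal S$ and have $(\{\g\},\cV(\rho))\in I\times[a,b]$ then tends to $C_0|I|\Phi(a,b)$. We sum over the blocks. A final incomplete block contains $o(N(T))$ zeros, and Theorem~\ref{thm2} follows.

\section{Proof of Theorem \ref{thm3}}

The lower bound follows from Theorem~\ref{thm1} on taking $\kappa=0$ and $b$ large but fixed.

For the upper bound, fix $a'<a$ and repeat the deduction in Section~\ref{sec2} with $\kappa=0$, with $[a',a]$ in place of $[a,b]$, and with $n_2$ in place of $n_1$. By \eqref{normalise}, when $V\in J$ every zero counted by $n_2$ has $\cV(\rho)<a$. Letting $a'\to-\infty$ after $T\to\infty$, we find that
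\[
\#\big\{\rho:0<\g\le T,\ \{\g\}\in I,\ \cV(\rho)<a\big\}\ge\big(|I|\,\Phi(-\infty,a)+o(1)\big)N(T).
\]
By \cite{Ell,Hla}, the number of all zeros with $0<\g\le T$ and $\{\g\}\in I$ is $(|I|+o(1))N(T)$. Subtraction completes the proof.

\section{Proof of Theorem \ref{thm4}}

By Theorem~\ref{thm1}, $\G$ has $\gg N(T)$ terms up to $T$ when $T$ is large. Put
\[
S_Y(v)=\sum_{\g\in\G,\ \g\le Y}e^{i\g v}.
\]
Using a Fej\'er kernel as a majorant, and then \eqref{count}, we have uniformly in $v_0$
\[
\int_{v_0-1}^{v_0+2}|S_Y(v)|^2dv\ll\sum_{\substack{0<\g,\g'\le Y\\|\g-\g'|\le1}}1\ll\frac{N(Y)^2}Y .
\]
Let $0<\delta<\frac12$. Since $|S_Y'|\le YN(Y)$, a point at which $|S_Y|>\delta N(Y)$ is the centre of an interval of length $\delta/Y$ on which $|S_Y|>\frac12\delta N(Y)$. It follows that the set
\[
\mathcal E(Y,\delta)=\{v:|S_Y(v)|>\delta N(Y)\}
\]
meets each unit interval in a set that can be covered by $O(\delta^{-3})$ intervals of length $1/Y$. Moreover, for large $Y$,
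\be\label{freeze}
S_T(v)\ll\delta N(T)\qquad\text{if }Y\le T\le(1+\delta)Y\text{ and }v\notin\mathcal E(Y,\delta).
\ee

Put $Y_j=(1+\delta)^j$. Since $\sum_jY_j^{-s}$ converges for every $s>0$, the $v$ lying in infinitely many of the sets $\mathcal E(Y_j,\delta)$ form a set of Hausdorff dimension zero. Take the union over $\delta=\frac13,\frac14,\dots$. By \eqref{freeze}, for $\alpha$ outside a set of dimension zero we have $S_T(2\pi\ell\alpha)=o(N(T))$ for every integer $\ell\ge1$. Weyl's criterion gives (i).

For (ii), cover $[Y,2Y]$ by $O(1/\delta)$ intervals $[Y_j,Y_{j+1}]$. For each $j$ and each $\ell\le1/\delta$, the $T\in[Y_j,Y_{j+1}]$ with $\ell\log T\in\mathcal E(Y_j,\delta)$ lie in $O_\delta(1)$ intervals of length one. For every other $T$, \eqref{freeze} and the Erd\H{o}s--Tur\'an inequality bound the discrepancy by
\[
\ll\delta+\sum_{\ell\le1/\delta}\frac{|S_T(\ell\log T)|}{\ell\,N(T)}\ll\delta\log(1/\delta).
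\]
Taking $\delta$ small in terms of $\e$ proves (ii).

\begin{thebibliography}{99}

\bibitem{AF} Alp\"oge, L., Furman, R.: \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{Bak} Baker, A.: \emph{The theory of linear forms in logarithms}, Transcendence Theory: Advances and Applications, Academic Press, London, 1977, 1--27.

\bibitem{BH} Bombieri, E., Hejhal, D. A.: \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. 80 (1995), 821--862.

\bibitem{Cic} \c{C}i\c{c}ek, F.: \emph{On the logarithm of the Riemann zeta-function near the nontrivial zeros}, Trans. Amer. Math. Soc. 374 (2021), 5995--6037.

\bibitem{CG} \c{C}i\c{c}ek, F., Gonek, S. M.: \emph{The uniform distribution modulo one of certain subsequences of ordinates of zeros of the zeta function}, arXiv preprint, October 2023.

\bibitem{Ell} Elliott, P. D. T. A.: \emph{The Riemann zeta function and coin tossing}, J. Reine Angew. Math. 254 (1972), 100--109.

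\bibitem{ET} Erd\H{o}s, P., Taylor, S. J.: \emph{On the set of points of convergence of a lacunary trigonometric series and the equidistribution properties of related sequences}, Proc. London Math. Soc. (3) 7 (1957), 598--615.

\bibitem{FGM} Fazzari, A., Gerspach, M., Minelli, P.: \emph{Selberg's central limit theorem weighted by linear statistics of zeta zeros}, arXiv:2507.04150.

\bibitem{Gon} Gonek, S. M.: \emph{An explicit formula of Landau and its applications to the theory of the zeta-function}, Contemp. Math. 143 (1993), 395--413.

\bibitem{GT} Green, B., Tao, T.: \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem{Hej} Hejhal, D. A.: \emph{On the distribution of $\log|\zeta'(\frac12+it)|$}, Number Theory, Trace Formulas and Discrete Groups, Academic Press, Boston, 1989, 343--370.

\bibitem{Hla} Hlawka, E.: \emph{\"Uber die Gleichverteilung gewisser Folgen, welche mit den Nullstellen der Zetafunktion zusammenh\"angen}, \"Osterreich. Akad. Wiss. Math.-Naturwiss. Kl. S.-B. II 184 (1975), 459--471.

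\bibitem{IK} Iwaniec, H., Kowalski, E.: \emph{Analytic Number Theory}, Amer. Math. Soc., Providence, RI, 2004.

\bibitem{Kna} Knausg{\aa}rd, K. M.: \emph{More than 83.9\% of the zeros of the Riemann zeta function are distinct and more than 67.35\% are simple and on the critical line}, arXiv:2610.08965.

\bibitem{La1} Lamzouri, Y.: \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

\bibitem{La2} Lamzouri, Y.: \emph{Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions}, arXiv:2610.26841.

\bibitem{LR} Li, X., Radziwi{\l}{\l}, M.: \emph{The Riemann zeta function on vertical arithmetic progressions}, Int. Math. Res. Not. (2015), no. 2, 325--354.

\bibitem{Mon} Montgomery, H. L.: \emph{Distribution of the zeros of the Riemann zeta function}, Proceedings of the International Congress of Mathematicians (Vancouver, 1974), vol. 1, 379--381.

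\bibitem{Rad} Rademacher, H. A.: \emph{Fourier analysis in number theory}, Symposium on Harmonic Analysis and Related Integral Transforms, Cornell Univ., Ithaca, NY, 1956.

\bibitem{RS} Radziwi{\l}{\l}, M., Soundararajan, K.: \emph{Conditional lower bounds on the distribution of central values in families of $L$-functions}, Acta Arith. 214 (2024), 481--497.

\bibitem{Sel} Selberg, A.: \emph{Contributions to the theory of the Riemann zeta-function}, Arch. Math. Naturvid. 48 (1946), no. 5, 89--155.

\bibitem{Tit} Titchmarsh, E. C.: \emph{The Theory of the Riemann Zeta-function}, second edition, Oxford University Press, Oxford, 1986.

\end{thebibliography}
\end{document}
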